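\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ep{\epsilon}\def\vr{\varrho}\def\pa{\partial}\def\pt{\partial_t}
\def\cP{{\mathcal P}}\def\cQ{{\mathcal Q}}\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}\def\cA{{\mathcal A}}\def\cY{{\mathcal Y}}
\def\bk{{\mathbf k}}\def\bn{{\mathbf n}}\def\bz{{\mathbf 0}}
\def\sT{{\mathsf T}}\def\sw{{\mathsf w}}\def\sD{{\mathsf D}}
\def\ii{{\mathrm i}}\def\id{{\mathrm{id}}}\def\pl{\preccurlyeq}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}

\title[Incompressible Approximation in the Presence of Loud Sound]
{Validity of the Incompressible Approximation in a Container Filled with Loud Sound}
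\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Incompressible approximation; ill-prepared data; solid-wall boundary condition; wave action; Stokes drift; time averages; small divisors.}

\begin{document}

\begin{abstract}
For a confined gas, the incompressible approximation has been justified when the acoustic velocity is at most comparable to the vortical velocity. We remove this restriction in almost every container. Let $\ep$ be the Mach number of the vortical motion and $\delta$ that of the sound. We allow any $\delta$ between $\ep$ and $\ep^\kappa$, with $\kappa>0$ arbitrarily small. The gas obeys the isentropic Euler equations with solid walls and a bulk viscosity as small as any prescribed power of $\ep$. We prove that no shock forms on any time interval where the incompressible Euler solution is smooth. The Leray projection of the velocity and the particle paths follow that solution with error $\delta^{1-\eta}$, for every $\eta>0$. In time-averages, and after an explicit correction of the incompressible data, the error is $\delta^{2-\eta}$. Without viscosity the same statements hold for as long as one Sobolev norm is bounded by a power of $1/\ep$. The proof filters the solution in time along particle paths. Conservation of wave action keeps energy out of high frequencies, and time reversal cancels the Stokes drift to all orders.
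\end{abstract}
\maketitle

\section{\bf Introduction and Statement of Main Theorem}

A gas in a closed container carries both eddies and sound, so it has two Mach numbers. One, denoted by $\ep$, compares the speed of the eddies with the speed of sound. The other, denoted by $\delta$, does the same for the velocity of the acoustic oscillation. The theory of the incompressible limit calls the data well-prepared if $\delta\ll\ep$ and ill-prepared if $\delta\sim\ep$. Nothing in the physics ties the two numbers together, and a slow current inside a ringing cavity has $\delta\gg\ep$. We ask whether such a current still obeys the incompressible equations.

There are two reasons to doubt it. Take the turnover time of the eddies as the unit. First, sound cannot leave the container, and a plane wave of amplitude $\delta$ steepens into a shock in a time of order $\ep/\delta$, which tends to zero. Second, a wave of amplitude $\delta$ gives the particles a mean velocity, the Stokes drift. Relative to the eddies its natural size is $\delta^2/\ep$, with corrections of size $\delta^4/\ep,\ \delta^6/\ep$ and so on. When $\delta=\ep^\kappa$ with $\kappa$ small, as many of these terms as one likes are unbounded.

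We show that neither effect occurs in almost every container. We add a very weak bulk viscosity to the Euler equations, which needs no new boundary condition. It enters the proof only to bound one derivative of the solution by a large power of $1/\ep$.

\subsection{Main results}
Let $\Omega\subset\mathbb R^d$, $d=2$ or $3$, be bounded and connected, with outward normal $\bn$. Let $p$ be a smooth pressure law with $p'(1)=1$. We study
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\pt\vr+\dv(\vr v)=0,\\
&\vr(\pt v+v\cdot\nabla v)+\ep^{-2}\nabla p(\vr)=\beta\,\nabla\dv v,\qquad v\cdot\bn|_{\pa\Omega}=0.
\end{aligned}\right.
\end{equation}
For $\beta=0$ these are the isentropic Euler equations. For $\beta>0$ they are the Navier--Stokes equations with zero shear viscosity. The data are
\begin{equation}\label{data}
\vr(0)=1+\delta\rho_0,\qquad v(0)=w_0+\frac\delta\ep\,\nabla\psi_0,
\end{equation}
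where $\rho_0,\psi_0,w_0\in C_c^\infty(\Omega)$ are arbitrary except that $\int\rho_0=0$. Compact support ensures that the compatibility conditions hold to all orders, for all values of the parameters.

Let $\cP$ be the Leray projection onto divergence-free fields tangent to $\pa\Omega$, and let $\cQ=1-\cP$. The incompressible Euler equations are
\begin{equation}\label{inc}
\pt\tilde v+\cP(\tilde v\cdot\nabla\tilde v)=0,\qquad \tilde v=\cP\tilde v .
\end{equation}

Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the acoustic frequencies of $\Omega$. Thus the $\lambda_j^2$ are the eigenvalues of the Neumann Laplacian $-\Delta_N$, with real orthonormal eigenfunctions $\phi_j$. We call $\Omega$ \emph{Diophantine} if for every $n$ there is $\tau_n$ such that, for all $N\ge2$,
\begin{equation}\label{dio}
|\bk\cdot\lambda|=\Bigl|\sum_{0<\lambda_j\le N}k_j\lambda_j\Bigr|\ge N^{-\tau_n}
\qquad\text{whenever } k_j\in\mathbb Z,\quad 0<|\bk|:=\sum|k_j|\le n .
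\end{equation}

\begin{theorem}\label{main}{\bf(Main Theorem)}
Given an integer $m\ge30$, $\kappa\in(0,1]$ and $L\ge1$, there is $\ell=\ell(m,\kappa,L)$ with the following property. Let $\Omega$ be a Diophantine domain of class $C^\ell$. Let $\tilde v\in C([0,T];H^m)$ solve \eqref{inc} with $\tilde v(0)=\cP w_0$, and let $\eta>0$. Then for all sufficiently small $\ep$ and all
\[\ep\le\delta\le\ep^\kappa,\qquad \ep^L\le\beta\le\ep,\]
the classical solution of \eqref{sys}, \eqref{data} exists on $[0,T]$, and for $0\le t\le T$,
\begin{align}
\|(\vr-1,\ep v)\|_{H^m}&\le\delta^{1-\eta},\label{est:a}\\
\|\cP v-\tilde v\|_{H^{m-6}}+\|X-\tilde X\|_{H^{m-6}}&\le\delta^{1-\eta},\label{est:b}\\
\Bigl\|\int_0^t(\cP v-\hat v)\Bigr\|_{H^{m-6}}&\le\delta^{2-\eta}.\label{est:c}
\end{align}
Here $X$ and $\tilde X$ are the flow maps of $v$ and $\tilde v$, and $\hat v$ solves \eqref{inc} with
\[\hat v(0)=\cP(w_0+\curl w_0\times\zeta_0),\qquad \zeta_0=\delta\,\nabla(-\Delta_N)^{-1}\rho_0 .\]

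For $\beta=0$, the same estimates hold on every interval $[0,T']\subset[0,T]$ on which the Euler solution exists and satisfies $\|(\vr,v)\|_{H^{m+1}}\le\ep^{-L}$.
\end{theorem}

The proof is completed in Section \ref{sec:proof}. In two dimensions $T$ is arbitrary, and cross products are read by embedding the plane in $\mathbb R^3$. The hypothesis on $\Omega$ is typical in the following sense, as shown in the Appendix.

\begin{proposition}\label{generic}
Let $\Omega_0$ be any smooth bounded domain, let $(e_i)_{i\ge1}$ be an orthonormal eigenbasis of the Laplacian of $\pa\Omega_0$, and let $\ell\ge100$. Fix $b$ large and $c>0$ small, so that $f_y=c\sum i^{-b}y_ie_i$ is small in $C^\ell$ for all $y\in[-1,1]^{\mathbb N}$. Then the domain bounded by the normal graph of $f_y$ over $\pa\Omega_0$ is Diophantine for almost every $y$, with respect to the product of uniform measures.
\end{proposition}

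When $\delta=\ep$, the extra hypothesis for $\beta=0$ holds on a time interval independent of $\ep$, by Lemma \ref{local}. Even in this classical regime we obtain new information.

\begin{corollary}\label{cor}
Let $\Omega$, $m$ and $\eta$ be as above, with $\kappa=L=1$. Consider the Euler equations, $\beta=0$, with the ill-prepared data \eqref{data} for $\delta=\ep$. There is $T_0>0$ such that, for small $\ep$,
\[\sup_{t\le T_0}\Bigl\|\int_0^t(\cP v-\hat v)\Bigr\|_{H^{m-6}}\le\ep^{2-\eta}.\]
\end{corollary}

\begin{remark}
The viscosity does not remove the sound. If $(\rho_0,\nabla\psi_0)\neq0$ and $\delta\gg\ep$, the acoustic energy is of order $(\delta/\ep)^2$. By \eqref{est:a}, the fraction of it dissipated on $[0,T]$ is $O(\beta\delta^{-2\eta})$. So the gas is very far from incompressible at all times, and yet its particles, hence all passive scalars, follow the incompressible flow.
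\end{remark}

\begin{remark}
The range of $\delta$ contains every power of $\ep$ for which the flow is ill-prepared or worse and its true Mach number tends to zero. The exponent in \eqref{est:b} is sharp up to $\eta$ whenever $\cP(\curl w_0\times\zeta_0)\ne0$. This follows from \eqref{est:c}, since $\hat v-\tilde v$ is then of order exactly $\delta$.
\end{remark}

\subsection{Literature}
The incompressible limit for well-prepared data goes back to Ebin \cite{Eb} and Klainerman and Majda \cite{KM}, and was treated in bounded domains by Schochet \cite{Sc1}. In the whole space sound disperses. This handles ill-prepared data \cite{Uk}, and even some families of data with unbounded norms \cite{DH}. For confined flows, the works we know take $\delta=O(\ep)$: see \cite{Sc2,Ga,Ma,Da} for the torus and Secchi \cite{Se2} for bounded domains. The same bound on the energy underlies the interpretation of the limit as motion under a strong constraining force \cite{DG}.

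Our starting point is the work of Cheng on the accuracy of the approximation in bounded domains. The error in the Leray projection is $O(\ep)$ for ill-prepared data \cite{Ch1} and $O(\ep^2)$ for well-prepared data \cite{Ch2}. The latter paper leaves open whether the first-order correction also vanishes without preparation, and Corollary \ref{cor} gives an answer for almost every domain. We also borrow from \cite{Ch2} the principle that an oscillating term acts on the slow dynamics only through its time-average.

In acoustic units, Theorem \ref{main} concerns solutions of size $\delta$ over times $\delta^{-1/\kappa}$, so it contains an almost global existence theorem. Under weak non-resonance conditions such as \eqref{dio}, theorems of this kind were proved on closed manifolds by Bambusi, Bernier, Gr\'ebert and Imekraz \cite{BBGI}, but for semilinear equations. For quasilinear equations, normal forms give approximate solutions to any order \cite{Ba}. The usual energy estimate compares these with true solutions only for times $O(\delta^{-1}|\log\delta|)$.

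Several ingredients below are classical. Wave action, Lagrangian means and pseudomomentum are from Andrews and McIntyre \cite{AM}, and the effect of Stokes drift on a weak current is the subject of \cite{CL}. The conserved bilinear form for Lagrangian displacements is that of \cite{FS}. Weber's formula is used as in \cite{Co}. The splitting into narrow frequency bands in Section \ref{sec:drift} is a modulated Fourier expansion \cite{CHL}, obtained here by filtering the exact solution. Generic rational independence of eigenvalues, without lower bounds, is proved in \cite{PS} for Dirichlet domains and in \cite{FHL} for closed manifolds. The last step of our Appendix is a quantitative, boundary version of the scheme used in \cite{FHL}.

\subsection{Wave action and reversibility}
Energy estimates fail on our time scale because a loud wave can Doppler-shift a weak one, and so multiply its energy, at a rate proportional to $\delta$. This process conserves the \emph{action} of the weak wave, which is its energy divided by its frequency. Condition \eqref{dio} prevents the low modes from creating action at high frequencies, so that action stays extremely small. Action controls only a weak norm. But a very small weak norm and a polynomially large strong norm give, by interpolation, a small intermediate norm. We measure frequency in time and along particle paths. This respects the wall, and it makes the vorticity slow whatever its spatial structure.

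The drift cancels for a different reason. Without resonances, the phases of the modes can be shifted independently without changing any mean quantity. A suitable shift makes the sound field even in time, and a motion that is even in time has no drift.

Section \ref{sec:local} gives short-time estimates that are uniform in the viscosity. Section \ref{sec:action} bounds the high frequencies, and Section \ref{sec:drift} bounds the drift. Section \ref{sec:proof} combines the two.

\section{\bf Leray Projection and Estimates Independent of the Viscosity}\label{sec:local}

From now on we use acoustic time. Set $u(t)=\ep v(\ep t)$, $r(t)=\log\vr(\ep t)$, $U=(r,u)$ and $\nu=\ep\beta\le\ep^2$, and write $\vr=e^r$. With $D=\pt+u\cdot\nabla$ and $\pi(r)=p(e^r)-p(1)$, the system becomes
\begin{equation}\label{ac}
Dr+\dv u=0,\qquad e^rDu+\nabla P=0,\qquad P=\pi(r)+\nu Dr,\qquad u\cdot\bn|_{\pa\Omega}=0,
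\end{equation}
to be solved for $0\le t\le T/\ep$. The physical energy does not increase, so
\begin{equation}\label{energy}\|U(t)\|_{L^2}\le C\delta\end{equation}
as long as $r$ is small. All Sobolev indices below are bounded in terms of $m,\kappa,L$, and $\ell$ is taken much larger than all of them.

We use the div--curl inequality $\|u\|_{H^s}\lesssim\|\dv u\|_{H^{s-1}}+\|\curl u\|_{H^{s-1}}+\|u\|_{L^2}$ for fields tangent to $\pa\Omega$. Since $\curl(f\nabla g)=\nabla f\times\nabla g$, it gives
\begin{equation}\label{prod}
\|\cP(f\nabla g)\|_{H^s}\lesssim\|f\|_{H^s}\|g\|_{C^1}+\|f\|_{C^1}\|g\|_{H^s},\qquad s\ge3 .
\end{equation}

Let $X$ be the flow of $u$ that equals the identity at a \emph{base time} $t_0$, and put $R=r\circ X$. Dots denote time derivatives, and $\nabla X^{T}w=\sum_iw^i\nabla X^i$. The momentum equation reads
\begin{equation}\label{lag}
\nabla X^T\ddot X+e^{-R}\nabla\bigl(\pi(R)+\nu\dot R\bigr)=0 .
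\end{equation}
Applying $\cP$ and integrating in time yields Weber's formula,
\begin{equation}\label{weber}
\cP(\nabla X^T\dot X)(t)=\cP u(t_0)-\nu\int_{t_0}^t\cP\bigl((e^{-R}-1)\nabla\dot R\bigr).
\end{equation}

\subsection{Short-time estimates}
For fixed $\nu$, problem \eqref{ac} with smooth compatible data and positive density has a unique local classical solution. See \cite{Sc1} for $\nu=0$ and \cite{Se1} for $\nu>0$. Higher regularity and continuation follow in the usual way from the a priori estimates below, whose point is that they are uniform in $\nu$. As in \cite{Sc1,Ch2}, they rest on time derivatives and on the vorticity $\omega=\curl u$. Write
\[N_s[f]=\sum_{j\le s}\|\pt^jf\|_{H^{s-j}},\qquad N_s=N_s[U].\]

\begin{lemma}\label{local}
Let $s\ge5$ and $0\le\nu\le1$. As long as $N_s$ is small,
\begin{gather}
\frac d{dt}\sum_{j\le s}\int_\Omega\bigl(\pi'(r)|\pt^jr|^2+e^r|\pt^ju|^2\bigr)+\nu\sum_{j\le s}\|\pt^j\dv u\|_{L^2}^2\le CN_s^3,\label{prog}\\
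N_s(t)\le C\sup_{[t_0,t]}\Bigl(\sum_{j\le s}\|\pt^jU\|_{L^2}+\|\omega\|_{H^{s-1}}+N_s^2\Bigr)+Ce^{-c(t-t_0)/\nu}N_s(t_0).\label{diag}
\end{gather}
The last term is absent if $\nu=0$. If $N_s(t_0)\le\alpha$ with $\alpha$ small, the solution continues to time $t_0+c/\alpha$ with $N_s\le C\alpha$. On every unit interval $I$ in this range,
\begin{equation}\label{crude}\nu\|\dv u\|_{H^s(I\times\Omega)}\le C\alpha .\end{equation}
\end{lemma}

\begin{proof}
Apply $\pt^j$ to the two equations in \eqref{ac} and test them with $\pi'(r)\pt^jr$ and $\pt^ju$. The commutators are $O(N_s^2)$ in $L^2$. There are no boundary terms because $\pt^ju\cdot\bn=0$. This proves \eqref{prog}.

Next, $D\omega$ is the sum of $e^{-r}\nabla r\times\nabla P$ and terms bilinear in $\nabla u$ and $\omega$. Since $\nabla P=-e^rDu$, we have $N_{s-1}[\nabla P]\lesssim N_s$. Hence
\begin{equation}\label{vort}
\frac d{dt}\|\omega\|_{H^{s-1}}^2\lesssim N_s^3,\qquad N_{s-2}[\pt\omega]\lesssim N_s^2 .
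\end{equation}
Let $i\ge1$ and $i+j\le s$. By the div--curl inequality and \eqref{vort},
\[\|\pt^ju\|_{H^i}\lesssim\|\pt^{j+1}r\|_{H^{i-1}}+\|\omega\|_{H^{s-1}}+\|\pt^ju\|_{L^2}+N_s^2 .\]
The momentum equation can be written $\nu D\nabla r+\nabla r=-\pt u+F$ with $N_{s-1}[F]\lesssim N_s^2$. So $g=\pt^j\nabla^ir$ satisfies
\[\nu\frac d{dt}\|g\|_{L^2}+\frac12\|g\|_{L^2}\le C\|\pt^{j+1}u\|_{H^{i-1}}+CN_s^2 .\]
Induction on $i$ gives \eqref{diag}. Together with \eqref{prog} and \eqref{vort}, this gives $N_s\le C\alpha$ for a time $c/\alpha$.

In \eqref{crude}, the pure time derivatives are bounded by \eqref{prog}. All other derivatives are bounded by the identity $\nu\nabla\dv u=e^rDu+\nabla\pi(r)$.
\end{proof}

\subsection{Smoothness in time at the start}
The boundary has only finite smoothness. Nevertheless the particle paths are, at early times, very close to paths that are infinitely smooth in $t$.

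\begin{lemma}\label{start}
Fix an integer $q\ge2$. For $t_0,t\in[0,\delta^{-1/4}]$ we have $X-\id=\xi'+O(\delta^q)$ uniformly, where $\|\pt^j\xi'\|_{L^\infty}\le C_j$ for every $j$. The smoothness required of $\pa\Omega$ depends on $q$ but not on $j$.
\end{lemma}

\begin{proof}
Take $s=6q+5$. By Lemma \ref{local}, $N_s\le C\delta$ on this interval. Write \eqref{ac} as $\pt U+(\dv u,\nabla r)=F(U)$, with the viscous term included in $F$. Let $U^0=0$. Let $U^{i+1}$ solve the linear acoustic system with source $F(U^i)$, the solid-wall condition, and the same data as $U$. At $t=0$ all time derivatives of the source lie in $C_c^\infty(\Omega)$, so all compatibility conditions hold.

A solution $V$ of the linear system with source $F$ satisfies
\[N_{s'}[V](t)\lesssim N_{s'}[V](0)+(1+t)\sup N_{s'}[F],\]
and this can be applied to each $\pt^jV$. By induction on $i$, for all $j$,
\[N_{s-2i}[\pt^jU^i]\le C_j\delta,\qquad N_{s-2i}[U-U^i]\le C\delta^{3i/4}.\]

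Now take $i=2q$. In the equation $\dot\xi=u(t,x+\xi)$ for $\xi=X-\id$, replace the right side by the Taylor polynomial of $u^{2q}(t,x+\xi)$ in $\xi$ of degree $2q$. Let $\xi'$ be the $2q$-th Picard iterate of the new equation, starting from $0$. We have $\xi=O(\delta^{3/4})$, and each iteration gains a factor $\delta^{3/4}$. Thus $\xi-\xi'=O(\delta^q)$. All time derivatives of $\xi'$ are bounded, since they involve only the $\pt^j\nabla^iu^{2q}$ with $i\le2q$.
\end{proof}

\section{\bf High-frequency Estimates Using Wave Action}\label{sec:action}

In this section and the next, $\eta\le1/20$, $\alpha=\delta^{1-\eta}$ and $0\le\nu\le\ep^2$. We assume
\begin{equation}\label{apriori}
N_m\le C\alpha\quad\text{on }[0,T_1],\qquad\text{where }\ \delta^{-1/2}\le T_1\le C/\ep .
\end{equation}
No lower bound on $\nu$ is used in these two sections.

\subsection{Parameters and filters}
First fix a large integer $q=q(m,\kappa,L)$. A quantity is called \emph{negligible} if it is $O(\ep^{cq})$ with $c=c(m,\kappa)>0$. By the choice of $q$, such a quantity will beat every power of $\ep$ that does not depend on $q$. Define $n_0=1$, $n_{j+1}=q(n_j+1)$ and $n=n_{q+1}$.

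Let $M=\delta^{-a}$, where $a>0$ is chosen last. By \eqref{dio} there is $\gamma=M^{-C}$, with $C$ independent of $a$, such that
\begin{equation}\label{gap}
|\bk\cdot\lambda|>4n\gamma\qquad\text{if }0<|\bk|\le2n+4\text{ and only frequencies }\lambda_j\le4nM\text{ occur.}
\end{equation}
Let $S_l$ be the union of the intervals $\bk\cdot\lambda+[-l\gamma,l\gamma]$ over all $|\bk|\le l$ that involve only frequencies $\lambda_j\le M$. Put
\[\Lambda=\{\lambda_j:\lambda_j>M\}\cup[4nM,\infty),\qquad S_l^\pm=S_l\pm\Lambda .\]
Then $S_l+S_{l'}\subset S_{l+l'}$. By \eqref{gap}, \emph{the sets $S_{n+1}$, $S_{n+1}^+$, $S_{n+1}^-$ are pairwise disjoint, and so are the intervals that make up $S_{n+1}$.}

For $l\le n$, take cutoffs $\chi_l^0,\chi_l^\pm$ that equal $1$ on $S_l,S_l^\pm$, are supported within distance $\gamma$ of these sets, and have $j$-th derivatives $O(\gamma^{-j})$. We take $\chi_l^0$ even and $\chi_l^-(\tau)=\chi_l^+(-\tau)$. They act as Fourier multipliers in time, and ``spectrum'' always refers to the time frequency $\tau$.

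Let $\sT=M/\gamma$. The derivatives of these cutoffs are supported in $|\tau|\le CM$. Hence their kernels have $L^1$ norm $O(M^{-\infty})=O(\delta^\infty)$ on $|t|\ge\sT$. Up to such errors, a filtered function on a window $|t|\le j\sT$ depends only on the original function on $|t|\le(j+1)\sT$. If the symbol has compact support, then $L^2$ and $L^\infty$ norms in time are comparable up to powers of $M$, and each time derivative costs a factor $CM$. This leads to the following conventions for Sections \ref{sec:action} and \ref{sec:drift}.

\begin{itemize}
\item Both $A\pl B$ and $A=O(B)$ mean $|A|\le CM^CB$, up to an error smaller than every power of $\delta$. The exponents of $M$ never depend on $a$. We choose $a$ so small that every power $M^C$ that occurs is at most $\delta^{-\eta/10}$.
\item Norms are $L^2$ in time over a window $|t|\le j\sT$, unless stated otherwise. The window on the left of an inequality may be shorter than the one on the right by a bounded multiple of $\sT$. The number of such steps is bounded in terms of $q$, so we start from a window $|t|\le\sT^*=J\sT$ with $J=J(q)$ large.
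\end{itemize}
Because of the second convention, a small term on the right is removed by iterating the inequality rather than by absorption.

\subsection{The equations along particle paths}
Fix a base time $t_0\in[2\sT^*,T_1-2\sT^*]$ and measure time from it. Let $Y=(\xi,R)$, where $\xi=X-\id$. We multiply $Y$ by a smooth cutoff, at scale $\sT^*$, that equals $1$ for $|t|\le\sT^*$ and $0$ for $|t|\ge2\sT^*$. By \eqref{apriori} and the chain rule, $N_m[Y]+N_m[\dot\xi]\pl\alpha$ at all times.

Let $\mathsf d$ be the signed distance to $\pa\Omega$. Conservation of mass, equation \eqref{lag} and the condition $\mathsf d(X)=0$ on $\pa\Omega$ give, for $|t|\le\sT^*$,
\begin{equation}\label{LN}
\cL Y=\cN(Y)+(r(t_0),0,0),\qquad \cL Y:=\bigl(R+\dv\xi,\ \ddot\xi+\nabla R,\ \xi\cdot\bn|_{\pa\Omega}\bigr).
\end{equation}
The three components of $\cN(Y)$ are
\[\dv\xi-\log\det(I+\nabla\xi),\qquad -\nabla\xi^T\ddot\xi-(p'(e^R)-1)\nabla R-\nu e^{-R}\nabla\dot R,\qquad \xi\cdot\bn-\mathsf d(x+\xi).\]
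For $3\le s\le m$, define the spatial norms
\begin{align*}
|Y|_s&=\|Y\|_{H^s}+\|\dot Y\|_{H^s}+\|\ddot Y\|_{H^s},\\
\|(f,g,b)\|_{\cY^s}&=\|(f,g)\|_{H^{s-1}}+\|\cP g\|_{H^s}+\|b\|_{H^{s-1/2}(\pa\Omega)}.
\end{align*}
The second component of $\cN$ is a sum of terms of the form $f\nabla g$. By \eqref{prod}, $\cN$ is therefore a $C^{q+1}$ map from a small ball of $|\cdot|_s$ into $\cY^s$. It satisfies $\cN(0)=0$ and $\|\cN'(0)\|\le C\nu$. Let $\cN_q$ be its Taylor polynomial of degree $q$.

The equation $\cL Y=(f,g,b)$ can be solved explicitly. Write $\cQ\xi=\nabla\Psi$ and $\cQ g=\nabla\Gamma$, with $\Psi,\Gamma$ of mean zero. Let $c_0=|\Omega|^{-1}(\int_\Omega f-\int_{\pa\Omega}b)$. Then
\begin{equation}\label{split}
\cP\ddot\xi=\cP g,\qquad R=\Gamma+c_0-\ddot\Psi,\qquad \Delta\Psi-\ddot\Psi=f-\Gamma-c_0,\qquad \pa_\bn\Psi=b .
\end{equation}

\begin{lemma}\label{linear}
Let $Y=(\xi,R)$ be any function whose norms are bounded by a power of $M$, with spectrum in $\gamma\le|\tau|\le CM$. Then
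\[|Y|_s\pl\|\cL Y\|_{\cY^s}+\|\xi\|_{L^2}.\]
If the spectrum is also at distance at least $\gamma$ from all $\pm\lambda_j$, the last term can be dropped.
\end{lemma}

\begin{proof}
The first equation in \eqref{split} bounds $\cP\xi$ in $H^s$, and the second bounds $R$ in terms of $\Psi$. It remains to bound $\Psi$ in $H^{s+1}$. For the first claim, start from $\|\Psi\|_{H^1}\lesssim\|\xi\|_{L^2}$ and apply elliptic regularity repeatedly. For the second, use the solution operator of the Neumann problem for $\Delta+\tau^2$. At distance $\gamma/4$ from the $\pm\lambda_j$ its norm is at most $M^C$. By Cauchy's formula each $\tau$-derivative costs $C/\gamma$. After a cutoff, it is thus a filter of the kind described above.
\end{proof}

\subsection{Separation of the spectrum}
Define
\[Z_l=\chi_l^0Y,\qquad V_l=(\chi_l^++\chi_l^-)Y,\qquad E_l=Y-Z_l-V_l .\]
The part $Z_l$ contains the slow motion, the modes below $M$ and their combination tones. The part $V_l$ contains the modes above $M$ with their sidebands. We measure the latter by
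\[\mathfrak t(t_0)=\|V_n\|_{L^2(-1,1;\,L^2\times H^{-1})},\qquad h(t_0)=\alpha^{q/2}+\sup_{|t'-t_0|\le\sT^*}\mathfrak t(t'),\qquad \sigma=\alpha^{1/4}h^{3/4}.\]
Note that $h\pl\alpha$ and $\alpha^q\le\sigma^2\pl\alpha h$.

Moving the base time within a window has three effects. It relabels the particles by a map close to the identity, adds to $\xi$ a function independent of $t$, and moves the cutoff. The last two change $\chi_l^\pm Y$ by less than any power of $\delta$, away from the ends of the windows. Therefore $V_n=O(h)$ in $L^2\times H^{-1}$ on a whole window.

Interpolate this with the bound $O(\alpha)$ in $H^m_{t,x}$. Since $(m-6)/(m+1)\ge3/4$, we get $V_n=O(\sigma)$ in $H^6_{t,x}$. For $l<n$ we have $\chi_l^\pm Y=\chi_l^\pm V_n$, so
\begin{equation}\label{tail}
\sup_t|\chi_l^\pm Y|_3\pl\sigma,\qquad \|\chi_l^\pm\xi\|_{L^2}\pl h .
\end{equation}
From now on let $Z=Z_{n_q}$ and $W=\chi_{n_q}^+Y$, with components $(Z_\xi,Z_R)$ and $(W_\xi,W_R)$.

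\begin{lemma}\label{separate}
In the norms $|\cdot|_3$ and $\cY^3$,
\begin{align}
Y&=Z+W+\overline W+O(\sigma^2),\label{dec}\\
\cL Z&=\cN_q(Z)+(r(t_0),0,0)+O(\sigma^2),\label{eqZ}\\
\cL W&=\cN_q'(Z)W+O(\sigma^2).\label{eqW}
\end{align}
\end{lemma}

\begin{proof}
Let $l=n_j$ with $j\le q$, and let $l'=n_{j+1}$. By Taylor's formula and \eqref{tail},
\begin{equation}\label{taylor}
\cN(Y)=\cN_q(Z_l)+\cN_q'(Z_l)\chi_l^+Y+\cN_q'(Z_l)\chi_l^-Y+O\bigl(\sigma^2+\alpha|E_l|_3\bigr).
\end{equation}
The first three terms on the right have spectra in $S_{l'}$, $S_{l'}^+$ and $S_{l'}^-$ respectively. The multiplier $1-\chi_{l'}^0-\chi_{l'}^+-\chi_{l'}^-$ annihilates them, as well as the constant term in \eqref{LN}. It is supported in $|\tau|\le4nM$, at distance at least $\gamma$ from $0$ and all $\pm\lambda_j$. Lemma \ref{linear} therefore gives
\[|E_{l'}|_3\pl\sigma^2+\alpha|E_l|_3 .\]
After $q$ steps $|E_{n_q}|_3\pl\sigma^2$, which is \eqref{dec}. To obtain the other two identities, apply $\chi_n^0$ and $\chi_n^+$ to \eqref{LN}, and use \eqref{dec} and \eqref{taylor} with $l=n_q$.
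\end{proof}

The sidebands of $W$ can reach small and even negative frequencies. The next lemma shows that they are harmless. Let $W_{\le B}$ be the part of $W$ selected by a smooth cutoff equal to $1$ for $\tau\le BM$ and to $0$ for $\tau\ge2BM$.

\begin{lemma}\label{low}
For each fixed $B>0$ we have $|W_{\le B}|_3\pl h$. Moreover $|W_{\le1/4}|_3\pl\alpha h$.
\end{lemma}

\begin{proof}
The spectrum of $W$ lies in $[-2nM,\infty)$ and misses $S_1\cup S_1^-$. The operator $\cN_q'(Z)$ has size $O(\alpha)$ and shifts frequencies by at most $2nM$. By \eqref{eqW},
\[\|\cL W_{\le B}\|_{\cY^3}\pl\alpha|W_{\le2B+2n}|_3+\alpha h .\]
Lemma \ref{linear} and \eqref{tail} give $|W_{\le B}|_3\pl h+\alpha|W_{\le2B+2n}|_3$. Iterating $q$ times proves the first claim.

The spectrum of $W_{\le1/4}$ lies below $M/2$, so it is at distance at least $\gamma$ from all $\pm\lambda_j$. The second claim now follows from the second part of Lemma \ref{linear}.
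\end{proof}

\subsection{The action of the high modes}
Fix a real Schwartz function $\varphi$ with spectrum in $[-1,1]$ and $\varphi\ge1$ on $[-1,1]$. Define
\[\cA(t_0)=\int_{\mathbb R}\varphi(t)^2A(t)\,dt,\qquad A(t)=\im\int_\Omega\vr(t_0)\,\dot W_\xi\cdot\overline{W_\xi}\,dx .\]
For a function $f$ with values in a Hilbert space, Plancherel's theorem gives
\begin{equation}\label{planch}
\int\varphi^2\im\langle\dot f,f\rangle\,dt=\frac1{2\pi}\int\tau\,\|\widehat{\varphi f}(\tau)\|^2\,d\tau .
\end{equation}

\begin{lemma}\label{action}{\bf(Coercivity and almost conservation)}
For $0\le t'\le1$,
\begin{align}
\mathfrak t(t_0)^2&\le C\cA(t_0)+M^C\alpha^2h^2,\label{coer}\\
\cA(t_0+t')-\cA(t_0)&\le M^C\bigl(\nu+\alpha^{3/4}h^{1/4}\bigr)h^2.\label{cons}
\end{align}
\end{lemma}

\begin{proof}
At frequencies $\tau\le1$, the function $\varphi W$ coincides with $\varphi W_{\le1/4}$. So \eqref{planch} and Lemma \ref{low} give
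\[\iint\vr(t_0)|\varphi W_\xi|^2\le\cA(t_0)+M^C\alpha^2h^2 .\]
The first component of \eqref{eqW} expresses $W_R$ as a combination of first derivatives of $W_\xi$ with $C^1$ coefficients. Hence
\begin{equation}\label{WR}\|W_R\|_{H^{-1}}\le C\|W_\xi\|_{L^2}+O(\sigma^2).\end{equation}
Since $V_n=W+\overline W+O(\sigma^2)$, this proves \eqref{coer}.

For \eqref{cons}, observe that $Y-Z$ and $W$ are both $O(\sigma)$. So in \eqref{eqW} we may replace $\cN_q'(Z)$ by $\cN'(Y)$. That is, $W$ solves the linearization about the \emph{exact} solution, with error $O(\sigma^2)$. Pass to the Eulerian variables $w=W_\xi\circ X^{-1}$ and $z=W_R\circ X^{-1}$. Up to $O(\sigma^2)$,
\[z=-\dv w,\qquad w\cdot\bn|_{\pa\Omega}=0,\qquad \vr D^2w=-\nabla\bigl(\pi'(r)z+\nu Dz\bigr)+z\nabla P+\nabla w^T\nabla P .\]
Now $\dot A=\im\int\vr\,D^2w\cdot\overline w$. Integrating by parts,
\[\int(z\nabla P+\nabla w^T\nabla P)\cdot\overline w=-\int\Bigl((\overline w\dv w+w\dv\overline w)\cdot\nabla P+\nabla^2P(w,\overline w)\Bigr)+O(\sigma^3).\]
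The integral on the right is real. The term $\pi'(r)z$ contributes $-\int\pi'(r)|z|^2+O(\sigma^3)$, whose main part is also real. Consequently
\[\dot A=-\nu\im\int Dz\,\overline z+O(\sigma^3)=-\nu\im\int\vr(t_0)e^{-R}\,\dot W_R\overline{W_R}+O(\sigma^3).\]

Let $g$ be the product of $W_R$ with the Taylor polynomial of $e^{-Z_R/2}$ of degree $q$. This factor is real, so
\[\dot A=-\nu\im\int\vr(t_0)\,\dot g\,\overline g+O(\sigma^3).\]
The spectrum of $g$ lies in $[-4nM,\infty)$, and its part below frequency $1$ involves only $W_{\le5n}$. By \eqref{planch} and Lemma \ref{low},
\[\frac d{dt'}\int\varphi(t-t')^2A(t)\,dt\le M^C(\nu h^2+\sigma^3).\]
Finally, $A$ is an integral with respect to mass, so relabeling the particles does not change it. Hence $\int\varphi(t-t')^2A\,dt$ equals $\cA(t_0+t')$ up to an error smaller than every power of $\delta$. This proves \eqref{cons}.
\end{proof}

\begin{theorem}\label{high}{\bf(No transfer to high frequencies)}
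Assume \eqref{apriori} and let $t_1=\delta^{-\eta}$. Then $h(t_0)\le C\alpha^{q/4}$ for all $t_0\in[2t_1,T_1-t_1]$. Consequently the following are negligible on a window around each such $t_0$:
\begin{itemize}
\item $Y-Z$, in $H^{m-1}_{t,x}$;
\item $\xi-Z_\xi$ and its time derivative, in $L^\infty_tH^{m-1}_x$;
\item $\cL Z-\cN_q(Z)-(r(t_0),0,0)$, in $\cY^{m-1}$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $\Theta=\alpha^{q/2}$. First let $t_1/2\le t_0\le4t_1$. By Lemma \ref{start}, the part of $\xi$ at frequencies above $M/4$ is $O(\delta^q)$. Lemma \ref{low} and \eqref{WR} then give $\mathfrak t(t_0)\pl\alpha h(t_0)$. Iterating, we find $\mathfrak t\le\Theta$ and $h\le2\Theta$ on $[t_1,3t_1]$. On this interval $|\cA|\pl\sigma^2\pl\alpha h$, so $|\cA|\le\Theta/2$ there.

Suppose that $\cA\le\Theta$ on $[2t_1,t_2]$, where $t_2\le T_1-t_1$. Since the filters look into the future, we first carry the bound a little beyond $t_2$. Let
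\[G(t)=\Theta+\sup_{[t_1,t]}\mathfrak t^2\le1 .\]
For $2t_1\le t\le t_2+(q+2)\sT^*$, estimate \eqref{cons} and the trivial bound $h\pl\alpha$ give $\cA(t)\le\Theta+M^C\alpha\,G(t+\sT^*)$. By \eqref{coer},
\[G(t)\le C\Theta+\alpha^{1/2}G(t+\sT^*).\]
After $q$ iterations, $G(t_2+2\sT^*)\le C\Theta$. Thus $h^2\le C\Theta$ on $[2t_1,t_2+1]$.

We return to \eqref{cons} with this better bound, and sum over at most $C/\ep$ unit intervals, starting from $2t_1$. For $q$ large,
\[\cA\le\tfrac12\Theta+M^C\ep^{-1}(\ep^2+\Theta^{1/8})\,\Theta\le\Theta\qquad\text{on }[2t_1,t_2+1].\]
By induction on $t_2$, we get $h\le C\alpha^{q/4}$ on the whole interval.

The three consequences follow from \eqref{tail}, \eqref{dec} and \eqref{eqZ} by interpolation. Indeed, each listed quantity is $O(\alpha)$ in the corresponding norm with $m$ in place of $m-1$.
\end{proof}

\section{\bf Drift Estimates Using Time Reversal}\label{sec:drift}

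The spectrum of $Z$ lies in disjoint narrow bands around the numbers $\bk\cdot\lambda$. There are at most $M^C$ of them, by Weyl's law. Write accordingly
\[Z=\sum_\bk Z_\bk,\qquad Z_\bk=(\xi_\bk,R_\bk),\qquad Z_{-\bk}=\overline{Z_\bk}.\]
The component $\xi_\bz$ is the mean displacement of the particles. We now show that the mean velocity is $\cP u$, with an error proportional to $\ep$, however large the sound is compared with $\ep$.

\begin{theorem}\label{drift}{\bf(Cancellation of the Stokes drift)}
Assume \eqref{apriori}. Let $t_0\in[2t_1,T_1-t_1]$ and suppose that $\|\cP u(t_0)\|_{H^{m-1}}\le C\ep$. Then, at the base time and in $H^{m-1}$,
\begin{align}
\dot\xi_\bz&=\cP u(t_0)+O(\ep\alpha),\label{drift1}\\
\cP\bigl((I+\nabla\xi_\bz)^T\dot\xi_\bz\bigr)&=\cP u(t_0)+O(\ep\alpha^2).\label{drift2}
\end{align}
\end{theorem}

\begin{proof}
All spatial norms in this proof have index $m-1$. Given real phases $\vartheta=(\vartheta_j)$, put
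\[Z^\vartheta=\sum_\bk e^{\ii\bk\cdot\vartheta}Z_\bk .\]
A product of at most $q$ factors from the bands $\bk_1,\bk_2,\dots$ has its spectrum in the interval of $S_n$ with label $\bk_1+\bk_2+\cdots$. Thus replacing $Z$ by $Z^\vartheta$ multiplies the $\bk$-th band of the residual $\cL Z-\cN_q(Z)-(r(t_0),0,0)$ by $e^{\ii\bk\cdot\vartheta}$. The bands can be separated by filters, so each of them is negligible by Theorem \ref{high}. Hence the residual of $Z^\vartheta$ is negligible too.

Let $\mathbf e_j$ be the $j$-th unit vector. For each $\lambda_j\le M$, choose $\vartheta_j$ so that $e^{\ii\vartheta_j}\int\xi_{\mathbf e_j}(0)\cdot\nabla\phi_j$ is real. Consider the odd part
\[\Xi(t)=Z^\vartheta(t)-Z^\vartheta(-t),\qquad \Xi_\bk(t)=Z_\bk^\vartheta(t)-\overline{Z_\bk^\vartheta(-t)},\qquad \mathfrak e=\ep+\sup_t|\Xi|_{m-1}.\]
The operators $\cL$ and $\cN_q$ commute with $t\mapsto-t$, except for the viscous term, which is $O(\nu\alpha)$. Therefore $\cL\Xi_\bk=O(\alpha\mathfrak e)$ for every $\bk$. We invert $\cL$ band by band.

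If $\bk\ne\bz,\pm\mathbf e_j$, Lemma \ref{linear} gives $\Xi_\bk=O(\alpha\mathfrak e)$.

If $\bk=\mathbf e_j$, the proof of that lemma bounds everything except the coefficient $c_j(t)$ of $\phi_j$ in the potential $\Psi$. By \eqref{split}, $\ddot c_j+\lambda_j^2c_j=O(\alpha\mathfrak e)$. On this band $\pt+\ii\lambda_j$ is invertible, so $\dot c_j-\ii\lambda_jc_j=O(\alpha\mathfrak e)$. Our choice of $\vartheta_j$ makes $c_j(0)=0$. The window has length $O(1)$ in our convention, so again $\Xi_{\pm\mathbf e_j}=O(\alpha\mathfrak e)$.

If $\bk=\bz$, the problem for $\Psi$ in \eqref{split} is uniformly invertible on functions of mean zero, which bounds $\Psi$ and $R$. We integrate the first equation of \eqref{split} twice and use $\Xi_\bz(0)=0$. Altogether,
\begin{equation}\label{odd}
\Xi_\bz=\bigl(2t\,\cP\dot\xi_\bz(0),\,0\bigr)+O(\alpha\mathfrak e),\qquad \Xi_\bk=O(\alpha\mathfrak e)\quad\text{for }\bk\ne\bz .
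\end{equation}
In particular $\cQ\dot\xi_\bz(0)=O(\alpha\mathfrak e)$.

Now replace $\xi$ by $Z_\xi$ in Weber's formula \eqref{weber}, which causes a negligible error, and extract the band $\bk=\bz$. This gives
\begin{equation}\label{meanweber}
\cP\bigl((I+\nabla\xi_\bz)^T\dot\xi_\bz\bigr)+\sum_{\bk\ne\bz}\cP\bigl(\nabla\overline{\xi_\bk}^{\,T}\dot\xi_\bk\bigr)=\cP u(t_0)+O(\ep^2\alpha^2).
\end{equation}
Up to sign, the sum is the projected pseudomomentum of the sound. It is unchanged by the phase shift. By \eqref{odd}, after the shift $\xi_\bk(0)$ is real and $\dot\xi_\bk(0)$ is imaginary, up to $O(\alpha\mathfrak e)$. So the terms $\bk$ and $-\bk$ cancel at $t=0$, and the sum is $O(\alpha^2\mathfrak e)$ there.

Since $2\dot\xi_\bz(0)$ is a component of $\dot\Xi_\bz(0)$, it is $O(\mathfrak e)$. Thus \eqref{meanweber} yields
\[\cP\dot\xi_\bz(0)=\cP u(t_0)+O(\alpha\mathfrak e).\]
Inserted in \eqref{odd}, this gives $\mathfrak e\pl\ep+\alpha\mathfrak e$. After $q$ iterations $\mathfrak e\pl\ep$, and both assertions follow.
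\end{proof}

\section{\bf Proof of the Main Theorem and Concluding Remarks}\label{sec:proof}

The symbol $O(\cdot)$ now has its usual meaning. We may assume $\eta\le1/20$. Since $\eta$ is arbitrary and $q$ does not depend on it, it suffices to prove the estimates with a fixed multiple of $\eta$ in the exponents. Let $X$ be the flow of $u$ based at time $0$, and $\tilde X$ the flow of $\ep\tilde v(\ep t)$.

Let $[0,T_*]$ be the largest subinterval of $[0,T/\ep]$, or of $[0,T'/\ep]$ if $\beta=0$, on which
\begin{equation}\label{boot}
N_m\le\alpha,\qquad \|X-\tilde X\|_{H^3}\le1,\qquad \|X\|_{H^{m-1}}\le K_0 .
\end{equation}
The constant $K_0$ is fixed in Step 1. Lemma \ref{local} gives $N_m\le C\delta$ for $t\le c/\delta$. It also extends the solution so that \eqref{apriori} holds with $T_1=T_*+\delta^{-1/2}$. The Jacobian of $X$ is close to $1$, so $X$ is uniformly bi-Lipschitz. We will improve all three bounds in \eqref{boot}.

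\smallskip
\emph{Step 1. The particle paths.}
Let $\sw(t)$ be the right side of \eqref{weber} with $t_0=0$. Since $\nu t\le C\ep$, we have $\sw=\ep\cP w_0+O(\ep\alpha^2)$ in $H^{m-1}$. Pushing \eqref{weber} forward by $X$,
\begin{equation}\label{push}
\cP u=\cP(X_*\sw),\qquad X_*\sw:=\sum_i(\sw^i\circ X^{-1})\,\nabla(X^{-1})^i .
\end{equation}
By \eqref{prod} and the tame estimates for composition with a bi-Lipschitz map, $\|\cP u\|_{H^3}\le C\ep$ and
\begin{equation}\label{tame}
\|\cP u\|_{H^{m-1}}+\|\cP u\circ X\|_{H^{m-1}}\le C\ep\|X\|_{H^{m-1}} .
\end{equation}
For small $\ep$, the constant $C$ does not depend on $K_0$. In particular Theorem \ref{drift} applies for $t_0\in[2t_1,T_*]$.

Take the kernel of the filter that extracts $Z_\bz$ from $Y$. Truncate it to $|t|\le\sT$ and normalize it to have integral one. Let $\langle\cdot\rangle$ denote convolution in time with this even kernel. Up to $O(\delta^\infty)$,
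\[\langle X\rangle(t_0)=(\id+\xi_\bz(0))\circ X(t_0),\qquad \pt\langle X\rangle(t_0)=\dot\xi_\bz(0)\circ X(t_0).\]
Hence $\langle X\rangle=X+O(M^C\alpha)$, and by \eqref{drift1},
\begin{equation}\label{meanvel}\pt\langle X\rangle=\cP u\circ X+O(M^C\ep\alpha).\end{equation}
The initial interval $[0,2t_1]$ contributes $O(\alpha t_1)$. Therefore
\begin{equation}\label{ode}
X(t)=\id+\int_0^t\cP u\circ X+O(\delta^{1-2\eta})\qquad\text{in }H^{m-1}.
\end{equation}
By \eqref{tame} and Gronwall's inequality, $\|X\|_{H^{m-1}}$ is bounded independently of $K_0$. We take $K_0$ to be twice this bound.

The flow $\tilde X$ satisfies \eqref{push} and \eqref{ode} with $\sw=\ep\cP w_0$ and no error. Consider bi-Lipschitz maps in a bounded set of $H^{m-1}\subset C^{m-3}$. On such a set, inversion and composition are Lipschitz for the $H^{m-4}$ distance. By \eqref{prod}, so are the maps $X\mapsto\cP(X_*\cP w_0)$ and $X\mapsto\cP(X_*\cP w_0)\circ X$. Gronwall's inequality now gives
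\begin{equation}\label{first}
\|X-\tilde X\|_{H^{m-4}}+\|\ep^{-1}\cP u(t)-\tilde v(\ep t)\|_{H^{m-4}}\le C\delta^{1-2\eta}.
\end{equation}
This improves the second bound in \eqref{boot}.

\smallskip
\emph{Step 2. The top derivatives of the vorticity.}
Differentiate $\dot X=u\circ X$ in space $m$ times. Since $X$ is bounded in $H^{m-1}$,
\[\pt\nabla^mX=(\nabla u\circ X)\nabla^mX+O(\|u\|_{H^m})\qquad\text{in }L^2 .\]
The fundamental matrix of this linear equation is $\nabla X(t)\nabla X(t')^{-1}$, which is bounded. So $\|X(t)\|_{H^m}\le C+C\int_0^tN_m$.

The curl of the integrand in \eqref{weber} is $\nabla e^{-R}\times\nabla\dot R$. Apply $m-1$ spatial derivatives, and integrate by parts in time in the one term that contains $\nabla^m\dot R$. Since $\|R\|_{H^m}\le C\alpha\|X\|_{H^m}$ and $\|\dot R\|_{H^{m-1}}\le C\alpha$, we obtain
\[\|\sw(t)\|_{H^m}\le C\ep+C\nu\alpha^2(1+t)\sup_{[0,t]}\|X\|_{H^m}.\]
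By \eqref{push} and \eqref{prod},
\begin{equation}\label{topvort}
\|\omega(t)\|_{H^{m-1}}\le C\bigl(\|\sw\|_{H^m}+\ep\|X\|_{H^m}\bigr)\le C\ep+C\ep\int_0^tN_m .
\end{equation}

\smallskip
\emph{Step 3. The time derivatives.}
Let $2t_1\le t_0\le T_*$ and $I=[t_0-1,t_0]$. We have
\begin{equation}\label{poly}
\|\dv u\|_{H^m(I\times\Omega)}\le\ep^{-C(m,L)} .
\end{equation}
For $\beta\ge\ep^L$ this follows from \eqref{crude}. For $\beta=0$ it follows from the assumed bound in $H^{m+1}$ and the equations. \emph{This is the only place where either hypothesis is used.}

Put $\alpha'=\alpha\delta^{\eta/(2m)}$. We claim that $\|\pt^jU\|_{L^2(I\times\Omega)}\le C\alpha'$ for $j\le m$. For $j<m$, this follows by interpolation between \eqref{energy} and \eqref{boot}. For $j=m$, we use the variables $X,R,Z$ based at $t_0$.

For the density, $\pt^mr=D^mr+O(\alpha^2)$ and $(D^mr)\circ X=\pt^mR$. By \eqref{energy}, $\pt^mZ_R=O(M^C\delta)$ in $L^2$. The difference $R-Z_R$ is negligible in $L^2$, by Theorem \ref{high}. Its time derivative of order $m+1$ is at most a fixed power of $1/\ep$, by \eqref{poly} and the identity $\pt^{m+1}R=-(D^m\dv u)\circ X$. By interpolation, $\pt^m(R-Z_R)$ is negligible for large $q$. The claim for $\pt^mr$ follows.

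For the velocity, $N_{m-1}[\nabla P]\le C\alpha$ implies $\pt^mu=-\nabla D^{m-1}P+O(\alpha^2)$. Split $D^{m-1}P=\Pi_1+\Pi_2$, where
\[\Pi_1\circ X=\pt^{m-1}\bigl(\pi(Z_R)+\nu\dot Z_R\bigr).\]
Then $\|\Pi_1\|_{H^1}\le M^C\sup\|R\|_{H^1}\le M^C(\delta\alpha)^{1/2}$. The function $\Pi_2$ is negligible in $L^2(I\times\Omega)$, by Theorem \ref{high} and the previous paragraph. Since $\pt^mu\cdot\bn=0$, we get, with norms in $L^2(I\times\Omega)$,
\[\|\pt^mu\|^2\le\alpha\|\nabla\Pi_1\|+\|\pt^m\dv u\|\,\|\Pi_2\|+C\alpha^3\le C\alpha'^2 .\]
This proves the claim. By \eqref{prog}, the bound also holds pointwise in time:
\[\sum_{j\le m}\|\pt^jU(t_0)\|_{L^2}\le C\alpha'.\]

Insert this and \eqref{topvort} into \eqref{diag}, applied on $[t-1,t]$. Together with the bound for early times, we obtain
\[N_m(t)\le C\alpha'+C\ep\int_0^tN_m .\]
Hence $N_m\le C\alpha'\le\alpha/2$. All bounds in \eqref{boot} have been improved, so $[0,T_*]$ is the whole interval. This proves \eqref{est:a}, and \eqref{first} is \eqref{est:b}.

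\smallskip
\emph{Step 4. Second-order accuracy.}
Again $X$ is based at time $0$. Write $O_j$ for a term of size $\delta^{j-C\eta}$, with $C$ an absolute constant. Define the acoustic displacement
\[\zeta=\nabla(-\Delta_N)^{-1}(\vr-1).\]
It satisfies $\dv\zeta=1-\vr$, $\zeta\cdot\bn=0$, $\zeta(0)=\zeta_0$, and
\begin{equation}\label{zeta}
\pt\zeta=\cQ(\vr u),\qquad \pt^2\zeta-\nabla\dv\zeta=O_2 .
\end{equation}
The filter $\langle\cdot\rangle$ keeps only frequencies below $\lambda_1/2$, up to $O(\delta^\infty)$. So the second equation gives $\langle\zeta\rangle=O_2$, and hence $\langle\zeta\circ X\rangle=O_2$.

The first equation gives $\pt(X-\zeta\circ X)=\cP u\circ X+O_2$. Also $\pt(\cP u\circ X)=O_2$. Thus $X-\zeta\circ X$ is affine in time, up to $O_2$, on intervals of length $2t_1$. Since the kernel is even,
\begin{equation}\label{meanX}\langle X\rangle=X-\zeta\circ X+O_2\qquad\text{for }t\ge2t_1 .\end{equation}
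These relations hold in $H^{m-4}$.

For small $\delta$, the solution $\hat v$ exists on $[0,T]$, is bounded in $H^m$, and equals $\tilde v+O(\delta)$ in $H^{m-1}$. Let $\hat u(t)=\ep\hat v(\ep t)$, with flow $\hat X$. Let $\Phi$ be the time-one flow of $-\zeta_0$, and put $F=\hat X\circ\Phi$. By Weber's formula and the definition of $\hat v(0)$,
\begin{equation}\label{F}
\det\nabla F=\vr(0)+O_2,\qquad \cP(\nabla F^T\dot F)=\ep\cP w_0+\ep O_2 .
\end{equation}
For $t\le2t_1$, both $F$ and $X-\zeta\circ X$ equal $\id-\zeta_0+t\ep\cP w_0+O_2$.

For $t\ge2t_1$, write $\langle X\rangle=F+\sD\circ F$. Then $\sD(2t_1)=O_2$. By Step 1, $\sD=O_1$ and $(\pt+\hat u\cdot\nabla)\sD=\ep O_1$ in $H^{m-4}$.

The map $\langle X\rangle$ satisfies both relations \eqref{F} as well. The first follows from \eqref{meanX}. The second follows from \eqref{drift2}, pulled back by $X(t_0)$, and \eqref{weber}. Moreover $\mathsf d(\langle X\rangle)=O_2$ on $\pa\Omega$, by \eqref{meanX}. Comparing the Jacobians and the boundary values gives $\dv\sD=O_2$ and $\sD\cdot\bn=O_2$. Hence $\cQ\sD=O_2$.

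Subtracting the two Weber relations and pushing forward by $F$ gives
\[\cP\bigl((\pt+\hat u\cdot\nabla)\sD+\nabla\sD^T\hat u\bigr)=\ep O_2 .\]
Since $\nabla\sD^T\hat u+\nabla\hat u^T\sD$ is a gradient, this becomes
\[\pt\cP\sD+\cP\bigl(\hat u\cdot\nabla\cP\sD-\nabla\hat u^T\cP\sD\bigr)=\ep O_2\qquad\text{in }H^{m-5}.\]
The energy estimates for $\cP\sD$ and its curl have growth rate $C\ep$. So $\sD=O_2$ up to time $T/\ep$.

Therefore $X\circ F^{-1}=\id+\zeta+O_2$ at all times. By \eqref{push} and \eqref{F},
\[\cP u=\cP\bigl((X\circ F^{-1})_*\hat u\bigr)+\ep O_2=\hat u-\cP(\curl\hat u\times\zeta)+\ep O_2\qquad\text{in }H^{m-6}.\]
Inverting $\nabla\dv$ in \eqref{zeta} shows that $\zeta=\pt O_1+O_2$. Since $\pt\hat u=O(\ep^2)$, an integration by parts in time gives $\int_0^t(\cP u-\hat u)=O_2$. In the original variables this is \eqref{est:c}, and the proof of the Main Theorem is complete. \qed

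\medskip
Corollary \ref{cor} follows from the case $\beta=0$. Indeed, for $\delta=\ep$, Lemma \ref{local} with $s=m+1$ bounds $(\vr,v)$ in $H^{m+1}$ on an interval $[0,T_0]$ independent of $\ep$.

Two questions remain open. The first is whether the polynomial bound assumed for $\beta=0$ always holds when $\delta$ exceeds $\ep$ by a power. Conservation of action does not stop a minute amount of sound from being shifted to ever higher frequencies, and we have not excluded that it eventually forms a very weak shock. The second is the effect of shear viscosity. It creates boundary layers, so \eqref{apriori} would have to be replaced by a conormal bound.

\section*{\bf Appendix}
\setcounter{equation}{0}\renewcommand{\theequation}{A.\arabic{equation}}

We prove Proposition \ref{generic}. Write $\mu_j=\lambda_j^2$. Since $\mu_j\asymp j^{2/d}$ uniformly in $y$, we may let $N$ bound the indices $j$ rather than the frequencies. If \eqref{dio} fails, there are $n$, a sequence $N\to\infty$, and vectors $\bk$ supported in $[1,N]$ with $0<|\bk|\le n$, such that $\bk\cdot\lambda\approx0$. Here $g\approx0$ means that $g=O(N^{-A})$ for every $A$ along the sequence.

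The fields on $\pa\Omega$ considered below are bounded by $N^C$ in $C^{50}$. By interpolation, if such a field is $\approx0$ in $L^2$, it is $\approx0$ in $C^{10}$. We use Hadamard's formulas for boundary variations (see \cite{He}) and Rellich's identity
\[\int_{\pa\Omega}(x\cdot\bn)(\mu_j\phi_j^2-|\nabla\phi_j|^2)=2\mu_j .\]
The latter shows that
\begin{equation}\label{rellich}\phi_j|_{\pa\Omega}\approx0\quad\text{is impossible for }j\ge1 .\end{equation}

\smallskip
\emph{Step 1. Small quantities can almost surely be differentiated.}
Let $g$ be a Lipschitz function on $[-1,1]$ whose derivative has total variation at most $B$. Cut the interval into at most $1+2B/b_1$ pieces, on each of which $g'$ varies by at most $b_1/2$. This shows that
\[\bigl|\{|g|\le b_0,\ |g'|\ge b_1\}\bigr|\le C(1+B/b_1)\,b_0/b_1 .\]
Suppose that for each $N$ we have $N^C$ functions $g(y)$ with this property in each variable $y_i$, with $B\le N^C$. By the Borel--Cantelli lemma, the following holds for almost every $y$. For each $A$ there is $A'$ such that, for large $N$, the bound $|g|\le N^{-A'}$ implies $|\pa_{y_i}g|\le N^{-A}$ for all $i\le N^A$.

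In our applications, the derivative $\dot g$ along a boundary variation $V$ is linear in $V$ and bounded by $N^C\|V\|_{C^{20}}$. Expanding $V$ in the basis $(e_i)$, we conclude that almost surely
\begin{equation}\label{principle}
g\approx0\ \Longrightarrow\ \dot g\approx0\quad\text{for all }V\text{ with }\|V\|_{C^{50}}\text{ bounded by a fixed power of }N .
\end{equation}
The same holds for tensor fields on the boundary, by applying \eqref{principle} to their components on nets of mesh $N^{-A}$ for each integer $A$. We may take the variation to be normal, with speed $V$. Indeed, a tangential part only adds a Lie derivative of a field that is $\approx0$.

\smallskip
\emph{Step 2. Gaps.}
Pull the Dirichlet form and the $L^2$ product back to $\Omega_0$, obtaining forms $\mathsf a_y$ and $\mathsf b_y$. The sum $\Sigma_j=\mu_0+\dots+\mu_j$ is the minimum, over subspaces of $H^1$ of dimension $j+1$, of the trace of $\mathsf a_y$ relative to $\mathsf b_y$. So for $j\le N+1$ it is Lipschitz and semiconcave in each $y_i$, with constants $N^C$. Thus $\pa_{y_i}\Sigma_j$ has total variation at most $N^C$, and Step 1 applies to $\mu_{j+1}-\mu_j$. By Chebyshev's inequality and Borel--Cantelli, almost surely we also have $|\pa_{y_i}^2\Sigma_j|\le N^Ci^2$ for all $i$ and all large $N$.

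Suppose that $\mu_{j+1}-\mu_j\approx0$ with $1\le j\le N$, and let $\mathsf h=\dot{\mathsf a}-\mu_j\dot{\mathsf b}$. By \eqref{principle}, $\mathsf h(\phi_j,\phi_j)\approx\mathsf h(\phi_{j+1},\phi_{j+1})$.

Next, increase $y_i$ by $t$, and test the minimum defining $\Sigma_j$ with the span of $\phi_0,\dots,\phi_{j-1}$ and $\phi_j+\theta t\phi_{j+1}$. For all real $\theta$, this gives
\[\tfrac12\pa_{y_i}^2\Sigma_j\le\theta^2(\mu_{j+1}-\mu_j)+2\theta\,\mathsf h(\phi_j,\phi_{j+1})+N^C .\]
Hence $\mathsf h(\phi_j,\phi_{j+1})^2\le N^Ci^2(\mu_{j+1}-\mu_j)$ in the direction $y_i$.

Put $\psi=\phi_j+\ii\phi_{j+1}$. For all $V$ as in \eqref{principle}, we obtain $\mathsf h(\psi,\psi)\approx0$. By Hadamard's formula,
\[\int_{\pa\Omega}V(\nabla\psi\cdot\nabla\psi-\mu_j\psi^2)\approx0 .\]
So $\nabla\psi\cdot\nabla\psi-\mu_j\psi^2\approx0$ on $\pa\Omega$. At a maximum of $|\psi|$ on $\pa\Omega$, the vector $\nabla\psi/\psi$ is purely imaginary. There the last expression has modulus at least $\mu_j|\psi|^2$. This contradicts \eqref{rellich}.

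Almost surely, then, the first $N$ gaps exceed $N^{-\tau}$ for some integer $\tau$ and all $N\ge2$. Where the gaps exceed $N^{-\tau}/2$, the $\mu_j$ and the quadratic expressions in $\phi_j$ are smooth in $y$, with polynomial bounds. After multiplication by a cutoff function of the gaps, Step 1 applies to them.

\smallskip
\emph{Step 3. Rapidly oscillating variations.}
Fix $x_0\in\pa\Omega$ and an orthonormal tangent frame at $x_0$. Let $(z_1,z_2)$ be Fermi coordinates on $\pa\Omega$ adapted to this frame, so that $|\nabla z_1|=1$. If $d=2$, then $z_1$ is arclength and all terms with $\pa_2$ are absent. Take $V=e^{\ii Kz_1}$ times a cutoff equal to $1$ near $x_0$, where $K=N^A$ and $A$ is arbitrary.

Drop the index $j$. The variation of $\phi$ solves
\[(\Delta+\mu)\dot\phi=-\dot\mu\phi,\qquad \pa_\bn\dot\phi=\dv_{\pa\Omega}(V\nabla\phi)+\mu V\phi .\]
We claim that on the boundary near $x_0$,
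\begin{equation}\label{wkb}
\dot\phi=e^{\ii Kz_1}(B_0+K^{-1}B_1+K^{-2}B_2)\phi+O(N^CK^{-2})\quad\text{in }C^1,
\end{equation}
with $C$ independent of $A$. To describe the $B_l$, give weight $1$ to a tangential derivative and weight $2$ to $\mu$. Then $B_l$ is a tangential differential operator, polynomial in $\mu$, whose terms have weights between $1$ and $l+1$. At $x_0$, modulo terms of lower weight,
\[B_0=\ii\pa_1,\qquad B_1=\mu+\pa_2^2,\qquad B_2=\tfrac{3\ii}2(\mu+\pa_2^2)\pa_1 .\]

To see this, let $\varsigma$ be the distance to the boundary. Insert the ansatz $e^{K(\ii z_1-\varsigma)}\sum_lK^{-l}b_l(z,K\varsigma)$, with $b_l$ polynomial in its last argument, and solve recursively. After a fixed number of terms the residuals are $O(N^CK^{-3})$ in $H^2$. By Step 2, the resolvent on the orthogonal complement of $\phi$ has norm at most $N^C$. The number $\dot\mu$ and the components along $\phi$ are $O(N^CK^{-3})$, by non-stationary phase. This gives \eqref{wkb}.

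No term of weight zero occurs, because there is none in the boundary datum. Curvature and derivatives of the metric only produce terms of lower weight. The top terms can therefore be computed in a half-space, with boundary value $\phi=e^{\ii\theta\cdot z}$. With $\mu'=\mu-\theta_2^2$, the multiplier is
\[\frac{\mu'-\theta_1(K+\theta_1)}{\sqrt{(K+\theta_1)^2-\mu'}}=-\theta_1+\frac{\mu'}K-\frac{3\mu'\theta_1}{2K^2}+O(K^{-3}),\]
which gives the stated formulas.

\smallskip
\emph{Step 4. Integer combinations.}
Suppose that $\bk\cdot\lambda\approx0$. On $\pa\Omega$, define
\[Q^s=\sum_jk_j\mu_j^{s+1}\phi_j^2,\qquad T^s_{ab}=\sum_jk_j\mu_j^s\,\pa_a\phi_j\,\pa_b\phi_j .\]
By \eqref{principle} and Hadamard's formula, $\operatorname{tr}T^{-1/2}-Q^{-1/2}\approx0$. By \eqref{wkb}, the variation of this field at $x_0$ is $-2KT_{11}^{-1/2}+O(N^C)$. Since $A$, the point $x_0$ and the frame are arbitrary, $T^{-1/2}\approx0$. Then $Q^{-1/2}\approx0$ as well.

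We now raise $s$ by one. Suppose that $Q^s\approx0$, so that its derivatives are also $\approx0$. The term of order $K^{-1}$ in $\dot Q^s$ gives
\[\sum_jk_j\mu_j^{s+1}\phi_j(\mu_j+\pa_2^2)\phi_j\approx0 .\]
If $d=2$, this says that $Q^{s+1}\approx0$. If $d=3$, we use $\pa_2^2Q^s\approx0$ to rewrite it as
\begin{equation}\label{r1}Q^{s+1}\approx T^{s+1}_{22}.\end{equation}

For $d=3$, suppose also that $T^s\approx0$. The combination $\pa_bT^s_{ac}+\pa_cT^s_{ab}-\pa_aT^s_{bc}$ shows that $\sum k_j\mu_j^s\,\pa_a\phi_j\,\pa_{bc}\phi_j\approx0$. Differentiating once more,
\[\mathsf S_{aebc}:=\sum_jk_j\mu_j^s\,\pa_{ae}\phi_j\,\pa_{bc}\phi_j\approx-\sum_jk_j\mu_j^s\,\pa_a\phi_j\,\pa_{ebc}\phi_j .\]
So, up to terms that are $\approx0$, $\mathsf S$ is a totally symmetric tensor.

In $\dot T^s_{22}$ and $\dot T^s_{11}$, the terms of total weight at most $3$ are sums of the types $\pa\phi\,\pa\phi$, $\pa\phi\,\pa^2\phi$ and $\mu\phi\,\pa\phi$. All of these sums are $\approx0$. At order $K^{-1}$, the terms of weight $4$ come from the operators
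\[\pa_2B_1=(\mu+\pa_2^2)\pa_2,\qquad \pa_1B_1+\ii B_2=-\tfrac12(\mu+\pa_2^2)\pa_1 .\]
They give
\begin{equation}\label{r2}T^{s+1}_{22}\approx\mathsf S_{2222},\qquad T^{s+1}_{11}\approx\mathsf S_{1122}.\end{equation}
The frame is arbitrary. So \eqref{r1} and the first relation in \eqref{r2} give
\[T^{s+1}(e,e)\approx\mathsf S(e,e,e,e)\approx Q^{s+1}\qquad\text{for every unit tangent vector }e .\]
By polarization, $\mathsf S_{1122}\approx Q^{s+1}/3$. The second relation in \eqref{r2} then reads $Q^{s+1}\approx Q^{s+1}/3$. Hence $Q^{s+1}\approx0$ and $T^{s+1}\approx0$.

In both dimensions we conclude that $\sum_jk_j\mu_j^{l+1/2}\phi_j^2\approx0$ on $\pa\Omega$ for $0\le l<n$. At most $n$ indices $j$ occur. By Step 2, the corresponding Vandermonde matrix has an inverse of size at most $N^C$. So $\phi_j|_{\pa\Omega}\approx0$ whenever $k_j\ne0$, which contradicts \eqref{rellich}. \qed

\end{document}
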